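\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Y}{\mathcal Y}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\title{\bf Large deviation principles at the Jensen--Varadhan speed for driven stochastic conservation laws in two and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract}: We prove a full large deviation principle for a scalar conservation law on $\T^N$, $N\ge2$, with a nonlinear flux in a fixed direction, when the viscosity, a conservative noise and its correlation length vanish together. The speed is the one at which non-entropic shocks have finite cost. Every weak solution costs exactly its Jensen--Varadhan entropy production, with no convexity assumption on the flux and no regularity assumption on the solution. Nevertheless, the Jensen--Varadhan functional is not the rate function. The rate function is convex, it can be finite on profiles which do not solve the conservation law, and it is given by a degenerate parabolic cell problem in which the transversal viscosity survives.

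\section{Introduction}
We study the probability that a driven diffusive system, observed on the hyperbolic scale, departs from the entropy solution of its conservation law. Fix $T>0$ and $N\ge2$, and write the points of the unit torus as $(x,y)\in\T\times\T^{N-1}$. Let $W$ be a cylindrical Wiener process on $L^2(\T^N;\R^N)$ and $\rho_\delta$ a standard mollifier of width $\delta$. We consider the It\^o equation
\begin{equation}\label{spde}
du+\partial_xf(u)\,dt=\eps\Delta u\,dt-\sqrt{2\eps\gamma}\,\dv\big(a(u)\,\rho_\delta*dW\big),\qquad u(0)=u_0,
\end{equation}
for a density $u\in[0,1]$, as $\eps,\gamma,\delta\to0$. Diffusion and noise act in all directions, and the flux points in one. This is the situation of a lattice gas in a constant field, whose flux is the field multiplied by the mobility $\sigma=a^2$.

Without noise, the solutions converge to the Kruzhkov solution of
\begin{equation}\label{cl}
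\partial_tu+\partial_xf(u)=0,\qquad u(0)=u_0 .
\end{equation}
In the kinetic formulation of Lions, Perthame and Tadmor \cite{LPT}, it is the weak solution whose entropy production measure $\mu$ is nonpositive. For first-order equations with a spatially regular stochastic forcing, well-posedness is due to Debussche and Vovelle \cite{DV}, and the Freidlin--Wentzell large deviation principle (LDP) was proved in every dimension by Dong, Wu, Zhang and Zhang \cite{DWZZ}. There the deviations are entropy solutions of a controlled equation, so the entropy condition is never violated.

A conservative noise of short range does violate it. For the one-dimensional totally asymmetric exclusion process, Jensen \cite{J} and Varadhan \cite{V} found that the deviations are weak solutions and proposed the positive entropy production as their cost. Quastel and Tsai \cite{QT} proved the full LDP for that process by means of exact formulas. Mariani \cite{M} introduced \eqref{spde} for $N=1$. Using his work with Bellettini, Bertini and Novaga \cite{BBMN}, he proved the upper bound with the functional $H(u)=\int\sigma^{-1}d\mu^+$, and the lower bound for a special class of weak solutions. Multidimensional versions of the variational problem were considered by Bellettini and Mariani \cite{BM} and by Barr\'e, Bernardin and Chetrite \cite{BBC}, and related functionals were studied at $BV$ solutions by Poliakovsky \cite{P}. The picture described in \cite{BBC}, with reference to \cite{BM}, is that the cost remains an entropy production on weak solutions and is infinite elsewhere. We know of no earlier LDP with matching bounds at this speed for $N\ge2$. In the diffusive scaling, unexpected deviations in dimension $N\ge2$ have been studied for a different model by Heydecker \cite{Hey}.

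Our aim is to prove the full LDP for \eqref{spde} in every dimension $N\ge2$. It shows that the first half of the above picture is true and the second half is false. The cost of every weak solution is exactly $H$. But the density can also oscillate across the drift, and this makes the rate function convex. Moreover, layers of thickness $\sqrt\eps$ exchange mass at a finite cost. As a result, the rate function is neither the convex envelope of $H$ nor the extension of $H$ to measure-valued solutions. We identify it through a cell problem which is hyperbolic along the drift and parabolic across it. Fluxes that are nonlinear in several directions, nonlinear diffusions, and the exclusion process itself are not treated.

The main difficulty is to produce an arbitrary finite-cost solution of the cell problem at the sharp cost. We do not approximate it by piecewise smooth solutions. We mollify it at the viscous scale with a kernel that depends on the point, a device used for $BV$ functions by Conti and De Lellis \cite{CDL} and Poliakovsky \cite{P0}. The resulting flux error has a large part and a uniformly small part. The large part is used as a control. Its cost is computed from a classification of blow-ups modelled on the split states of De Lellis, Otto and Westdickenberg \cite{DOW}, and no rectifiability is needed. The small part may be too expensive, and we discard it. This is allowed by a duality estimate in the tradition of Oleinik \cite{O}: the solutions of the adjoint equation have bounded variation along the drift, uniformly in $\eps$. The cells are then assembled by a local $L^1$ contraction. The last step is the weak convergence approach \cite{BD,MSZ}, as in \cite{DWZZ}.

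Section 2 contains the setting and the basic estimates, and Section 3 the main results. The skeleton equation is analysed in Section 4. The LDP and the properties of the rate function are proved in Section 5.

\section{Preliminaries}
Let $Q=[0,T]\times\T^N$, with points $z=(t,x,y)$. We write $\|\cdot\|_p$ for the norm of $L^p(Q)$, or of $L^p(\T^N)$ at a fixed time. Let $\Y$ be the set of nonnegative measures on $Q\times[0,1]$ whose marginal on $Q$ is the Lebesgue measure (Young measures). With the weak topology it is compact, convex and metrizable. For $u:Q\to[0,1]$, let $\nu_u\in\Y$ be the image of the Lebesgue measure under $z\mapsto(z,u(z))$. Then $\nu_{u_n}\to\nu_u$ if and only if $u_n\to u$ in $L^1(Q)$. Given an entropy $\eta$, the letter $q$ denotes a primitive of $\eta'f'$.

\subsection{Hypotheses}
The following is assumed throughout.
\begin{description}
\item[Hypothesis H] The flux $f$ belongs to $C^2([0,1])$, and every level set of $f'$ has Lebesgue measure zero. The function $\sigma$ is Lipschitz on $[0,1]$, positive on $(0,1)$ and zero at $0$ and $1$, and $a=\sqrt\sigma$. The datum $u_0:\T^N\to[0,1]$ is measurable.
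\end{description}
For the stochastic equation we also need
\begin{description}
\item[Hypothesis N] $a\in C^2([0,1])$, and $\delta=\delta(\eps)$, $\gamma=\gamma(\eps)$ satisfy $\delta\eps^{-3/2}\to0$ and $\gamma\delta^{-N-2}\to0$.
\end{description}
We extend $f$ to a Lipschitz $C^2$ function on $\R$ which is affine on no interval, and we extend $a$ by zero.

\subsection{Controlled solutions and cell solutions}
For $\eps\in(0,1]$ and $\kappa>0$, put $D_y=\sqrt\kappa\,\nabla_y$ and $D=(\sqrt\eps\,\partial_x,D_y)$. The skeleton equation with control $h\in L^2(Q;\R^N)$ is
\begin{equation}\label{sk}
\partial_tw+\partial_xf(w)=D\cdot\big(Dw-2a(w)h\big).
\end{equation}
Equation \eqref{spde} corresponds to $\kappa=\eps$. A fixed $\kappa$ describes a layer of thickness $\sqrt{\eps/\kappa}$ after rescaling $y$.

Parabolic equations are understood in the sense of distributions, in the class $C([0,T];L^2)\cap L^2(0,T;H^1)$. If $\partial_tw+\partial_xf(w)=D\cdot(Dw-\cJ)$ with $\cJ\in L^2$, and $\eta'$ is Lipschitz, then
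\begin{equation}\label{chain}
\partial_t\eta(w)+\partial_xq(w)=D\cdot\big(\eta'(w)(Dw-\cJ)\big)-\eta''(w)(Dw-\cJ)\cdot Dw .
\end{equation}
In particular,
\begin{equation}\label{energy}
\sup_t\|w(t)\|_2^2+\|Dw\|_2^2\le2\|w(0)\|_2^2+2\|\cJ\|_2^2 .
\end{equation}
We need only a simple part of the $L^1$ theory of skeleton equations, for which see \cite{FG}.

\begin{lemma}\label{kato}
For every $h$ and every $[0,1]$-valued datum, \eqref{sk} has a unique $[0,1]$-valued solution $w=S_{\eps,\kappa}(h)$. Let $w'$ be a $[0,1]$-valued solution of \eqref{sk} with $D\cdot F+g$ added to the right side, where $F\in L^2$ and $g\in L^1$. Put $e=w-w'$.

(i) If $F=0$ and $\zeta=\zeta(y)\in[0,1]$ is smooth, then
\[
\sup_t\int|e(t)|\zeta\le\int|e(0)|\zeta+\|g\|_1+C\|D_y^2\zeta\|_\infty+C\|D_y\zeta\|_\infty\|h\|_2 .
\]
It suffices that the two equations hold for $y$ near $\supp\zeta$.

(ii) If $a$ is Lipschitz and $g=0$, then for every $\lambda>0$
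\[
\sup_t\|e(t)\|_1\le\|e(0)\|_1+C\lambda\big(\eps^{-1}+\|h\|_2^2\big)+C\lambda^{-1}\|F\|_2^2 .
\]
\end{lemma}
\begin{proof}
Let $\beta(r)=(r^2+\lambda^2)^{1/2}$. Then $\beta''\le1/\lambda$ and $r^2\beta''\le\lambda$, while $|r|\beta''$ is bounded by $1$ and tends to zero pointwise as $\lambda\to0$. Multiply the equation for $e$ by $\beta'(e)\zeta$ and integrate. By Young's inequality, the terms on the right which contain neither $g$ nor a derivative of $\zeta$ are at most
\begin{equation}\label{young}
\int\zeta\beta''(e)\Big[-\tfrac12|De|^2+C\big(\eps^{-1}e^2+|a(w)-a(w')|^2|h|^2+|F|^2\big)\Big].
\end{equation}
This gives (ii). For (i), use $|a(w)-a(w')|^2\le C|e|$ and let $\lambda\to0$. Uniqueness follows. For existence, apply Schauder's theorem to the equation in which $f$ is continued by constants outside $[0,1]$. The same computation with $(\beta(r)+r)/2$ compares the solution with the constant solutions $0$ and $1$.
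\end{proof}

\begin{dfn}[Cell solution]
Let $\kappa>0$, and let $U_0:\T\to[0,1]$ be a measurable function of $x$ alone. A cell solution is a triple $(U,h,\mu)$ with the following properties. The function $U:Q\to[0,1]$ has $\nabla_yU\in L^2$, the control $h$ is in $L^2(Q;\R^{N-1})$, and $\mu$ is a finite signed measure on $[0,T)\times\T^N\times[0,1]$. With $B=D_yU-2a(U)h$, every $\eta\in C^2([0,1])$ satisfies
\begin{equation}\label{cell}
\partial_t\eta(U)+\partial_xq(U)=D_y\cdot\big(\eta'(U)B\big)-\eta''(U)B\cdot D_yU+\int_{[0,1]}\eta''(v)\,\mu(\cdot,dv)
\end{equation}
against test functions in $C^1_c([0,T)\times\T^N)$, with initial value $\eta(U_0)$. The cost of $U$ is
\[
\mathcal C_\kappa(U)=\inf_{h,\mu}\Big\{\|h\|_2^2+\int\frac{d\mu^+}{\sigma(v)}\Big\},\qquad\inf\emptyset=\infty .
\]
\end{dfn}

\begin{dfn}[Jensen--Varadhan functional, \cite{BBMN,M}]\label{JV}
Let $u:Q\to[0,1]$. Suppose that, for a finite signed measure $\mu$ and all $\eta\in C^2([0,1])$, we have $\partial_t\eta(u)+\partial_xq(u)=\int\eta''(v)\mu(\cdot,dv)$ in the same sense, with initial value $\eta(u_0)$. Then $H(u)=\int\sigma(v)^{-1}d\mu^+$. Otherwise $H(u)=\infty$.
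\end{dfn}
The choice $\eta(v)=v$ shows that $H$ is finite only on weak solutions of \eqref{cl}.

\subsection{A compactness result}
The next lemma is a variant of Tartar's theorem \cite{T}.
\begin{lemma}\label{comp}
Let $V_n$ and $\nabla_yV_n$ be bounded in $L^2_{loc}(O)$, where $O\subset\R^{N+1}$ is open. Suppose that for every $\eta\in C^2(\R)$ with $\eta'$ compactly supported,
\[
\partial_t\eta(V_n)+\partial_xq(V_n)=\partial_xF_n+\dv_yF_n'+m_n,
\]
where $F_n\to0$ in $L^2_{loc}$, $F'_n$ is bounded in $L^2_{loc}$, and the measures $m_n$ are locally uniformly bounded. Then a subsequence of $V_n$ converges in $L^1_{loc}(O)$.
\end{lemma}
\begin{proof}
Let $\nu_z$ be the Young measure of a subsequence, and take two such pairs $(\eta,q)$ and $(\tilde\eta,\tilde q)$. Write $\eta_n^\ell$ for the mollification of $\eta(V_n)$ in $y$ at scale $\ell$, and similarly for the other three functions. For fixed $\ell$ their $y$-derivatives are bounded. By Murat's lemma \cite{Mu}, $\partial_t\eta_n^\ell+\partial_xq_n^\ell$ and $\partial_t\tilde\eta_n^\ell+\partial_x\tilde q_n^\ell$ are precompact in $H^{-1}_{loc}$. So the div-curl lemma applies to $(\eta_n^\ell,q_n^\ell,0)$ and $(\tilde q_n^\ell,-\tilde\eta_n^\ell,0)$. The mollification errors are $O(\ell)$ in $L^2_{loc}$, uniformly in $n$. Letting $\ell\to0$, we get for a.e.\ $z$
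\[
\iint\big([\eta][\tilde q]-[q][\tilde\eta]\big)\,\nu_z(dv)\nu_z(dv')=0,\qquad[\eta]=\eta(v)-\eta(v').
\]
By uniform approximation we may take $\eta'=1_{[-R,R]}$ and $\tilde\eta'=f'1_{[-R,R]}$. The integrand is then $|L|\int_L(f')^2-(\int_Lf')^2$, where $L$ is the part of $[-R,R]$ between $v$ and $v'$. It is positive unless $|L|=0$. Since $R$ is arbitrary, $\nu_z$ is a Dirac mass.
\end{proof}

\subsection{Global well-posedness of (\ref{spde})}
Write $\rho_\delta*W=\sum_jg_j\beta_j$ with independent Brownian motions $\beta_j$. Then $\sum|g_j|^2\le C\delta^{-N}$ and $\sum|\dv g_j|^2\le C\delta^{-N-2}$. Under Hypothesis N it follows that
\begin{equation}\label{ito}
\sum_j|\dv(a(u)g_j)|^2\le C\big(\delta^{-N}|\nabla u|^2+\delta^{-N-2}\big).
\end{equation}
The following is proved for $N=1$ in \cite{M}, and we recall the standard argument.
\begin{prp}
Under Hypothesis N and for small $\eps$, \eqref{spde} has a unique probabilistically strong solution $u^\eps$ with values in $[0,1]$ and $\E\|\nabla u^\eps\|_2^2<\infty$.
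\end{prp}
\begin{proof}
For this proof extend $a$ to $C_b^2(\R)$. Since $\gamma\delta^{-N}$ is small, \eqref{ito} makes the equation coercive. Galerkin approximation and compactness, as in \cite{FlG}, give a martingale solution. For two solutions with difference $e=u-u'$,
\[
\sum_j|\dv((a(u)-a(u'))g_j)|^2\le C\delta^{-N}|\nabla e|^2+C_\delta e^2(1+|\nabla u'|^2).
\]
In It\^o's formula for $\int(\beta(e)+e)/2$, the first term is absorbed by the negative term in \eqref{young}, and the second contributes $O(\lambda)$. Hence $\E\|e^+(t)\|_1\le\|e^+(0)\|_1$. This gives $0\le u\le1$ and pathwise uniqueness. The Yamada--Watanabe theorem completes the proof.
\end{proof}

\section{The rate function and statement of the main results}
Random elements $X^\eps$ of $\Y$ satisfy the LDP with speed $1/\gamma$ and lower semicontinuous rate function $I$ if, for every Borel set $E$,
\[
-\inf_{E^o}I\le\liminf_{\eps\to0}\gamma\log\mathbb P(X^\eps\in E)\le\limsup_{\eps\to0}\gamma\log\mathbb P(X^\eps\in E)\le-\inf_{\bar E}I .
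\]
As $\Y$ is compact, this is equivalent \cite{DE} to the Laplace principle
\begin{equation}\label{laplace}
\lim_{\eps\to0}-\gamma\log\E\,e^{-\Phi(X^\eps)/\gamma}=\min_\Y(I+\Phi)\qquad\text{for all }\Phi\in C(\Y).
\end{equation}

For a datum $U_0(x)$ and a Lipschitz function $G(t,x,v)$, the cell problem is
\begin{equation}\label{Lam}
\Lambda_\kappa(U_0,G)=\sup_U\Big\{\int_QG(t,x,U(z))\,dz-\mathcal C_\kappa(U)\Big\},\qquad\Lambda=\sup_{\kappa>0}\Lambda_\kappa .
\end{equation}
We will see that $\Lambda=\lim_{\kappa\to0}\Lambda_\kappa$. A superscript $y$ denotes the section of a function at a fixed $y$. Define
\begin{equation}\label{rate}
I(\nu)=\sup_{G\in\mathrm{Lip}(Q\times[0,1])}\Big\{\int G\,d\nu-\int_{\T^{N-1}}\Lambda(u_0^y,G^y)\,dy\Big\},\qquad\nu\in\Y .
\end{equation}
This function is convex and lower semicontinuous.

\begin{thm}\label{main}
Let $N\ge2$ and assume Hypotheses H and N. Then $\nu_{u^\eps}$ satisfies the LDP on $\Y$ with speed $1/\gamma$ and rate function $I$.
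\end{thm}
By contraction, $u^\eps$ satisfies the LDP in the weak topology of $L^2(Q)$. The cost of a profile $u$ is then the minimum of $I$ over the Young measures with barycentre $u$.

\begin{thm}\label{props}
Assume Hypothesis H.

(i) $I(\nu_u)=H(u)$ for every measurable $u:Q\to[0,1]$. Under Hypothesis N, therefore,
\[
\lim_{r\to0}\liminf_{\eps\to0}\gamma\log\mathbb P(\|u^\eps-u\|_1<r)=\lim_{r\to0}\limsup_{\eps\to0}\gamma\log\mathbb P(\|u^\eps-u\|_1<r)=-H(u).
\]
In the remaining statements $u_0$ is a constant $\bar u\in(0,1)$.

(ii) If $f''(\bar u)\ne0$, there is $\nu$ with $I(\nu)<\infty$ whose barycentre is not a weak solution of \eqref{cl}.

(iii) Extend $H$ to $\Y$ by $+\infty$, and let $H^{**}$ be its closed convex envelope. There are $c,C>0$ such that, for every $T$, some $\nu\in\Y$ satisfies $I(\nu)\le C$ and $H^{**}(\nu)\ge cT-C$.

(iv) Let $\pi$ be a probability measure with mean $\bar u$ and compact support in $(0,1)$, not a Dirac mass. Then $I(dz\otimes\pi)=\infty$.
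\end{thm}
The measure in (iv) is a measure-valued solution of \eqref{cl}. If Definition \ref{JV} is applied with $\eta$ and $q$ averaged over the Young measure, its entropy production is carried by $t=0$ and has finite cost. Thus (ii)--(iv) rule out the three natural candidates for the rate function.

Both theorems rest on a deterministic result. Let $S_\eps=S_{\eps,\eps}$ with datum $u_0$. For $A\in\mathbb N\cup\{\infty\}$ put
\[
I^A_\eps(\nu)=\inf\big\{\|h\|_2^2:\ \nu_{S_\eps(h)}=\nu,\ \sqrt\eps\,\|h\|_\infty\le A\big\}.
\]
\begin{thm}\label{gamma}
Under Hypothesis H, $I_\eps^\infty$ $\Gamma$-converges to $I$ on $\Y$. Moreover, every sequence $\eps\to0$ has a subsequence along which, for all $\Phi\in C(\Y)$,
\begin{equation}\label{bounded}
\lim_{A\to\infty}\lim_{\eps\to0}\,\inf_\Y(I_\eps^A+\Phi)=\min_\Y(I+\Phi).
\end{equation}
\end{thm}
Hypothesis H allows $f=\sigma=v(1-v)$. In this case $I^\infty_\eps$ is, after a change of time, the action of Kipnis--Olla--Varadhan type \cite{KOV} for the weakly asymmetric exclusion process in the field $1/\eps$. Theorem \ref{gamma} gives its strong field limit.

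\section{Skeleton equation}
\subsection{The lower bound for the cost}
The following argument adapts the one in \cite{BBMN}.
\begin{lemma}\label{liminf}
Let $\eps\to0$ along a sequence, and let $h^\eps$ be bounded in $L^2$.

(i) For fixed $\kappa$ and datum $U_0$, the sequence $S_{\eps,\kappa}(h^\eps)$ is precompact in $L^1(Q)$. If it converges to $U$, then $\mathcal C_\kappa(U)\le\liminf\|h^\eps\|_2^2$.

(ii) If $S_\eps(h^\eps)\to u$ in $L^1(Q)$, then $H(u)\le\liminf\|h^\eps\|_2^2$.
\end{lemma}
\begin{proof}
(i) Let $w=S_{\eps,\kappa}(h^\eps)$. Precompactness follows from \eqref{chain}, \eqref{energy} and Lemma \ref{comp}. Take a subsequence which realizes the lower limit and along which the $y$-components of $h^\eps$ converge weakly to some $h$. Put $\hat h=(0,h)$ and $X=Dw-(0,D_yU)$, so that $X\rightharpoonup0$. Consider the images under $z\mapsto(z,w(z))$ of the measures
\[
\big(2a(w)(h^\eps-\hat h)\cdot X-|X|^2\big)dz\qquad\text{and}\qquad|h^\eps-\hat h|^2dz,
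\]
and let $\mu$ and $\lambda$ be their limits along a further subsequence. Expanding the products and passing to the limit in \eqref{chain} gives \eqref{cell}. By Young's inequality $\mu\le\sigma(v)\lambda$. The mass of $\lambda$ is $\lim\|h^\eps\|_2^2-\|h\|_2^2$, which proves (i).

(ii) Argue in the same way with $\hat h=0$ and $X=Dw$. The divergence term in \eqref{chain} now tends to zero.
\end{proof}

\subsection{Classification of blow-ups}
A jump is a pair $J=(\alpha,\beta)\in[0,1]^2$. Its speed is $s_J=(f(\beta)-f(\alpha))/(\beta-\alpha)$, or $f'(\alpha)$ if $\alpha=\beta$. Let $V_J$ equal $\alpha$ for $x<s_Jt$ and $\beta$ for $x>s_Jt$. For $v$ between $\alpha$ and $\beta$ put
\[
d_J(v)=\sgn(\beta-\alpha)\big(f(\alpha)+s_J(v-\alpha)-f(v)\big),
\]
and put $d_J=0$ elsewhere. The entropy production of $V_J$ per unit time is $d_J(v)dv$. We write
\[
c(J)=\int\frac{d_J^+}{\sigma}\,dv,\qquad|d_J|_1=\int|d_J|\,dv .
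\]

\begin{lemma}\label{rigid}
Let $V:\R^2\to[0,1]$ be measurable, $P$ a finite signed measure on $[0,1]$, and $n\ge0$ a Radon measure on $\R^2$. Suppose that
\[
\partial_t\eta(V)+\partial_xq(V)=\Big(\int\eta''\,dP\Big)n\qquad\text{for all }\eta\in C^2 .
\]
If $P\otimes n=0$, then $V$ is constant. Otherwise there are a jump $J$ with $\alpha\ne\beta$ and a set $\cT$, equal to $\R$ or to a half-line, such that after a translation in $x$ the following holds. The measure $P\otimes n$ is the product of $d_J(v)dv$ and the measure $dt$ on $\{(t,s_Jt):t\in\cT\}$, and almost everywhere
\begin{equation}\label{far}
|V-V_J|(t,x)\le\big|\{v\in[0,1]:|f'(v)-s_J|\dist(t,\R\setminus\cT)\le|x-s_Jt|\}\big| .
\end{equation}
\end{lemma}
\begin{proof}
Let $\chi_v=1_{V>v}$ for $v\in\R$. The assumption says that $(\partial_t+f'(v)\partial_x)\chi_v=-\partial_vP\otimes n$. If $P\otimes n=0$, put $g=0$. Otherwise, testing in $(t,x)$ shows that $g=-\partial_vP$ is a bounded function with compact support, $g\ne0$ and $\int g=0$. In both cases
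\begin{equation}\label{split}
(\partial_t+f'(v)\partial_x)\chi_v=g(v)\,n
\end{equation}
for all $v$ outside a null set. Only such levels $v$ are used below.

\emph{Step 1: cones.} Call $d=\pm(1,f'(v))$ admissible for $v$ if $\pm g(v)\ge0$. Then $\chi_v$ is nondecreasing in the direction $d$. Let $v<v'$ have linearly independent admissible directions $d,d'$, and let $C(d,d')$ be the open cone that they span. Since $\chi_v\ge\chi_{v'}$, moving first along $d'$ and then along $d$ gives
\begin{equation}\label{cone}
\chi_v(z')\ge\chi_{v'}(z)\quad\text{for a.e.\ }(z,z')\text{ with }z'-z\in C(d,d').
\end{equation}
This has two consequences.

(a) Let $g(v)=g(v')=0$ and $f'(v)\ne f'(v')$. The four cones fill the plane up to a null set, so $\chi_{v'}=0$ a.e.\ or $\chi_v=1$ a.e. In particular $V$ is constant when $g=0$.

(b) Let $g(v)g(v')\ne0$ and $z_1\in\supp n$. By \eqref{split}, $\chi_{v'}$ does not vanish a.e.\ near $z_1$. So $\chi_v=1$ on $z_1+C(d,d')$, and $n=0$ there. Thus the symmetric set $\Sigma=\supp n-\supp n$ does not meet $C(d,d')$.

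\emph{Step 2: the support of $n$ lies in a line.} Assume $g\neq0$, and let $[\alpha,\beta]$ be the smallest interval outside which $g=0$ a.e. Each alternative in (a) makes $g$ vanish above $v'$ or below $v$. Hence all zeros of $g$ in $(\alpha,\beta)$ belong to one level set of $f'$, and $g\ne0$ a.e.\ in $(\alpha,\beta)$. Since $\int g=0$, both signs occur. By connectedness, some $v_0$ is a limit of levels with $g>0$ and also of levels with $g<0$.

Put $s=f'(v_0)$ and $b=f'-s$, and pass to the frame moving with speed $s$. Levels with $g\ne0$ then provide admissible directions converging to $(1,0)$, and others converging to $(-1,0)$. Take a further level with $gb\ne0$, and let $d$ be its admissible direction. By (b) and symmetry, $\Sigma\subset\{x=0\}\cup\R d$. Two choices of $d$ with different slopes give $\Sigma\subset\{x=0\}$. After a translation, $\supp n\subset\{x=0\}$.

\emph{Step 3: traces.} Discard the null set of levels with $b(v)=0$. By \eqref{split},
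\begin{equation}\label{traces}
\chi_v(t,x)=\chi_v^\pm\big(t-x/b(v)\big)\quad\text{for }\pm x>0,\qquad b(v)(\chi_v^+-\chi_v^-)(t)\,dt=g(v)\,n .
\end{equation}
The traces $\chi_v^\pm$ take the values $0,1$ and are nonincreasing in $v$. Hence $n=n_01_\cT(t)dt$ for a constant $n_0>0$ and a set $\cT$ of positive measure. For a.e.\ $v\in(\alpha,\beta)$, the difference $\chi_v^+-\chi_v^-$ is $1_\cT$ or $-1_\cT$, and by monotonicity the sign does not depend on $v$. Reflecting $x$ if necessary, we take it positive. Then $n_0g=b1_{(\alpha,\beta)}$. With $J=(\alpha,\beta)$, the identity $\int g=0$ gives $s=s_J$ and $n_0P=d_J\,dv$. On $\cT$ the traces agree with those of $V_J$ at a.e.\ level, so \eqref{traces} implies \eqref{far}.

\emph{Step 4: the set $\cT$.} Take $v<v'$ in $(\alpha,\beta)$ with $b(v)\ne b(v')$, and let $\varsigma$ be the sign of $1/b(v')-1/b(v)$. Insert \eqref{traces} in $\chi_{v'}\le\chi_v$, first for $x>0$ and then for $x<0$. For a.e.\ $(t_1,t_2)$ with $\varsigma(t_2-t_1)>0$ we get
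\[
\chi^+_{v'}(t_1)\le\chi_v^+(t_2),\qquad\chi^-_{v'}(t_2)\le\chi^-_v(t_1).
\]
If $t_1\in\cT$, this gives $\chi_v^+(t_2)=1$ and $\chi_{v'}^-(t_2)=0$. Choose such pairs in three disjoint intervals. Two of them, $v_1<v_1'<v_2<v_2'$, have the same $\varsigma$. Then $\chi^+_{v_2}(t_2)=1$ and $\chi^-_{v_2}(t_2)\le\chi^-_{v_1'}(t_2)=0$, so $t_2\in\cT$. Thus $1_\cT$ is monotone up to a null set.
\end{proof}

\subsection{The cost of a mollification}
Fix $\theta>0$. A kernel is a nonnegative $K\in C_c^\infty((0,\infty)\times\R^N)$ of integral one. For $V:\R^{N+1}\to[0,1]$ put
\[
r_K[V]=K*f(V)-f(K*V)+\partial_xK*V,\qquad p_K[V]=\frac{(|r_K[V]|-\theta)_+^2}{4\sigma(K*V)},
\]
with $0/0=0$. Since $|\partial_xK|^2\le2\|\partial_x^2K\|_\infty K$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{vac}
|r_K[V]|^2\le C\min(K*V,\,1-K*V).
\end{equation}
The constant is uniform over the convex hull of finitely many kernels. For $K$ in such a hull, $p_K[V](z)$ is therefore bounded, and it is jointly continuous in $K$, $z$ and $V\in L^1_{loc}$. Let
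\[
c_K(J)=\int_\R p_K[V_J](0,x,0)\,dx .
\]

\begin{lemma}\label{kernels}
There are kernels $K_1,\dots,K_l$ such that every jump $J$ satisfies $c_{K_i}(J)\le c(J)+\theta|d_J|_1$ for some $i$.
\end{lemma}
\begin{proof}
For a fixed kernel, $c_K$ is continuous on $[0,1]^2$ and vanishes near the diagonal. The function $c$ is lower semicontinuous, and $|d_J|_1$ is continuous and positive off the diagonal. By compactness, it suffices to find for each $J$ with $\alpha\ne\beta$ a kernel with $c_K(J)\le c(J)$.

Choose a smooth function $\omega$ with $|d_J|<\omega\le|d_J|+\theta/4$. The monotone solution of $|\Psi'|=\omega(\Psi)$ goes from $\alpha$ to $\beta$ on a bounded interval. Continue it by constants. Then smooth its two corners monotonically, within zones where $|d_J(\Psi)|\le\theta/4$ and $|\Psi'|\le\theta/2$. Let $K$ be $\Psi'(x-s_Jt)/(\beta-\alpha)$ times a smooth probability density in $(t,y)$ with compact support in $\{t>0\}$. At $t=0$ we have
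\[
K*V_J=\Psi,\qquad|r_K[V_J]|=\big|d_J(\Psi)+|\Psi'|\big| .
\]
The last quantity is at most $\theta$ in the smoothing zones, and at most $2d_J^+(\Psi)+\theta$ elsewhere. Hence $c_K(J)\le\int(d_J^+)^2/(\sigma\omega)\,dv\le c(J)$.
\end{proof}

Let $(U,h,\mu)$ be a cell solution, extended periodically in space. We use the dilations $\eps\cdot(t,x,y)=(\eps t,\eps x,\sqrt\eps\,y)$, and set $U_{z,\eps}(z')=U(z+\eps\cdot z')$. Let $m$ be the sum of $(|D_yU|^2+|h|^2)dz$ and the marginal of $|\mu|$ on $Q$.

\begin{prp}\label{molli}
There is a smooth partition of unity $\phi_1,\dots,\phi_l$ on $Q$ with the following property. Let $K(z)=\sum_i\phi_i(z)K_i$. Let $p^\eps(z)=p_{K(z)}[U_{z,\eps}](0)$ for $\sqrt\eps<t<T-\sqrt\eps$, and $p^\eps(z)=0$ for all other $t\in\R$. Then
\[
\limsup_{\eps\to0}\frac1\eps\int p^\eps\,dz\le\int\frac{d\mu^+}{\sigma}+\theta\,(m(Q)+1).
\]
\end{prp}
\begin{proof}
The partition is arbitrary until Step 4. Write $\mu=P_z(dv)m(dz)$ and $B_R=(-R,R)^{N+1}$. Put
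\[
m_{z,\eps}(E)=\eps^{-(N+1)/2}m(z+\eps\cdot E),
\]
and define $\mu_{z,\eps}$ in the same way. Then $U_{z,\eps}$ solves \eqref{cell} with control $\sqrt\eps\,h(z+\eps\cdot z')$ and measure $\mu_{z,\eps}$, and the role of $m$ is played by $m_{z,\eps}$.

\emph{Step 1: small energy.} There are $R_0,c_0>0$, independent of the partition, such that for small $\eps$
\begin{equation}\label{small}
m_{z,\eps}(B_{R_0})\le c_0\quad\Longrightarrow\quad p^\eps(z)=0 .
\end{equation}
Otherwise there are rescaled solutions $V_k$ on $B_k$ with energy at most $1/k$, such that $|r_K[V_k](0)|>\theta$ for some $K$ in the convex hull of the $K_i$. By Lemma \ref{comp} a subsequence converges in $L^1_{loc}$. The limit is independent of $y$ and has no entropy production. By Lemma \ref{rigid} it is constant, which is a contradiction.

\emph{Step 2: blow-ups.} The Besicovitch covering theorem holds for centred rectangles with sides parallel to the axes whose shapes are totally ordered by inclusion \cite[Chapter I]{G}. Hence Radon measures can be differentiated with respect to each other along the rectangles $z_0+\eps\cdot B_1$. Split $m=m^a+m^s$ with respect to the Lebesgue measure. For $m^a$-a.e.\ $z_0$ we have $m_{z_0,\eps}(B_R)=O(\eps)$ for every $R$.

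For $m^s$-a.e.\ $z_0$, the measure $P_{z_0}$ has total variation one. Moreover, on the rectangles centred at $z_0$, both $m^a$ and $|P_z(\psi)-P_{z_0}(\psi)|m(dz)$ are negligible compared with $m$, for every $\psi\in C([0,1])$. Fix such a point with $t_0>0$, and put $\varphi(\eps)=m_{z_0,\eps}(B_1)$. In the rescaled equation \eqref{cell}, take $\eta$ with $P_{z_0}(\eta'')=1$ and a cutoff equal to one on $B_1$ and supported in $4\cdot B_1$. This gives
\[
\varphi(\eps)\le C+o(1)\,\varphi(4\eps).
\]
By iteration $\varphi$ is bounded near zero, so the measures $m_{z_0,\eps}$ are locally uniformly bounded.

By Lemma \ref{comp}, every sequence $\eps\to0$ now has a subsequence along which
\[
U_{z_0,\eps}\to V\ \text{ in }L^1_{loc},\qquad m_{z_0,\eps}\rightharpoonup m_\infty,\qquad\mu_{z_0,\eps}\rightharpoonup P_{z_0}\otimes m_\infty .
\]
The rescaled $y$-gradients and controls tend to zero in $L^2_{loc}$. So $V$ is independent of $y$, the limit equation forces $m_\infty=n\otimes dy$, and Lemma \ref{rigid} applies.

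Let $Z$ be the set of $z$ such that $P_z=d_J\,dv/|d_J|_1$ for some jump $J$ with $\alpha\neq\beta$. The map $J\mapsto d_J/|d_J|_1$ is continuous and injective off the diagonal. So $Z$ is a Borel set and $J=J(z)$ is a Borel function on it. We have shown that either $m_\infty=0$, or $z_0\in Z$ and, with $J=J(z_0)$ and up to a translation, $m_\infty$ is the measure $|d_J|_1dt\,dy$ on $\{x=s_Jt,\ t\in\cT\}$ and \eqref{far} holds.

\emph{Step 3: averaging.} Fix $\lambda\in(0,1)$, take $R$ large, and put $R'=(1+\lambda)R$. Define
\[
\Pi(z)=\int_{B_R}p^\eps(z+\eps\cdot z')\,dz',\qquad M(z)=m_{z,\eps}(B_{R'}),\qquad\varrho=\Pi/M .
\]
By \eqref{small}, $p^\eps(z)\le Cm_{z,\eps}(B_{R_0})$. Hence $\varrho\le C_1$, with $C_1$ independent of $\eps,R,\lambda$ and the partition. Fubini's theorem gives
\begin{equation}\label{fub}
\frac1\eps\int p^\eps\,dz=\frac1{\eps|B_R|}\int\varrho M\,dz=\int\frac1{|B_R|}\int_{B_{R'}}\varrho(z_0+\eps\cdot z')\,dz'\,m(dz_0).
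\end{equation}
We claim that for $m$-a.e.\ $z_0$ and every $z'$,
\begin{equation}\label{claim}
\limsup_{\eps\to0}\varrho(z_0+\eps\cdot z')\le1_Z(z_0)\frac{c_{K(z_0)}(J(z_0))}{|d_{J(z_0)}|_1}+o_R(1),
\end{equation}
where $o_R(1)\to0$ as $R\to\infty$, uniformly in $z'$.

If $t_0=0$, and for $m^a$-a.e.\ $z_0$, the numerator $\Pi$ vanishes for small $\eps$. At the other points, take a sequence which realizes the upper limit and along which the blow-ups converge. If $\supp m_\infty$ does not meet the closure of $z'+B_{R+R_0}$, then $\Pi$ again vanishes for small $\eps$, by \eqref{small}. If it does, then since $\cT$ contains a half-line,
\[
\liminf_{\eps\to0}M(z_0+\eps\cdot z')\ge M_\infty:=m_\infty(z'+B_{R'})\ge c\lambda|d_J|_1R^N .
\]
Write $K=K(z_0)$. By \eqref{small}, $p_K[V]$ vanishes outside $\supp m_\infty+\overline{B_{R_0}}$. Together with \eqref{far} and Hypothesis H, this gives
\[
\int_\R p_K[V](t,x,y)\,dx\le c_K(J)1_\cT(t)+\omega_0(\dist(t,\partial\cT)).
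\]
Here $\omega_0$ is bounded, tends to zero at infinity, and does not depend on the subsequence. Suppose $t\in\cT$ and $p_K[V](t,x,y)\ne0$ at a point of $z'+B_R$. Then, for large $R$, the point of $\supp m_\infty$ with the same $(t,y)$ lies in $z'+B_{R'}$. Therefore
\[
\lim_{\eps\to0}\Pi(z_0+\eps\cdot z')=\int_{z'+B_R}p_K[V]\le\frac{c_K(J)}{|d_J|_1}M_\infty+o(R^N),
\]
which proves \eqref{claim}. In \eqref{fub} let $\eps\to0$, then $R\to\infty$, then $\lambda\to0$. Since $\varrho\le C_1$, Fatou's lemma gives
\begin{equation}\label{avg}
\limsup_{\eps\to0}\frac1\eps\int p^\eps\,dz\le\int_Z\min\Big\{C_1,\frac{c_{K(z)}(J(z))}{|d_{J(z)}|_1}\Big\}\,m(dz).
\end{equation}

\emph{Step 4: choice of the partition.} Split $Q$ into Borel sets $Z_i$ such that $K_i$ satisfies the inequality of Lemma \ref{kernels} for $J(z)$ whenever $z\in Z\cap Z_i$. Take smooth partitions of unity converging $m$-a.e.\ to $(1_{Z_i})$. By dominated convergence, the right side of \eqref{avg} tends to a number not larger than
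\[
\int_Z\Big(\frac{c(J(z))}{|d_{J(z)}|_1}+\theta\Big)m(dz)\le\int\frac{d\mu^+}\sigma+\theta\,m(Q).\qedhere
\]
\end{proof}

\subsection{Construction of the controls}
The next estimate shows that a uniformly small error in the $x$-flux is harmless, whatever it would cost as a control. It relies on the flux having a fixed direction.

\begin{lemma}\label{dual}
Let $b\in L^\infty(Q)$ and $\partial_te+\partial_x(be)=D\cdot De+\partial_xr+D\cdot F+g$. For every smooth $\psi$ there is $C_\psi$, independent of $\eps$, $\kappa$ and $b$, such that
\[
\Big|\int_Qe\psi\Big|\le C_\psi\Big(\|e(0)\|_1+\|g\|_1+\int_0^T\|r(t)\|_\infty dt+(1+\|b\|_\infty)^{1/2}\|F\|_2\Big).
\]
\end{lemma}
\begin{proof}
First let $b$ be smooth, and solve $\partial_t\varphi+b\partial_x\varphi+D\cdot D\varphi=-\psi$ with $\varphi(T)=0$. Then $\|\varphi\|_\infty\le T\|\psi\|_\infty$. The derivative $\partial_x\varphi$ solves a backward parabolic equation in divergence form, so $\|\partial_x\varphi(t)\|_1\le\|\partial_x\psi\|_{L^1(Q)}$. Multiplying the equation by $\varphi$, we obtain
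\[
\|D\varphi\|_2^2\le\|\varphi\|_\infty\big(\|b\|_\infty\|\partial_x\varphi\|_1+\|\psi\|_1\big)\le C_\psi(1+\|b\|_\infty).
\]
Testing the equation for $e$ with $\varphi$ gives the claim. For general $b$, take smooth $b_k\to b$ a.e.\ with $|b_k|\le\|b\|_\infty$. Replacing $b$ by $b_k$ changes $F$ by $\eps^{-1/2}((b_k-b)e,0)$, which tends to zero in $L^2$.
\end{proof}

\begin{prp}\label{recov}
Let $\mathcal C_\kappa(U)<\infty$ and $\tau>0$. There are $A<\infty$ and controls $h^\eps$ with $\sqrt\eps\,\|h^\eps\|_\infty\le A$ such that, for the datum $U_0$,
\[
\limsup_{\eps\to0}\|S_{\eps,\kappa}(h^\eps)-U\|_1\le\tau,\qquad\limsup_{\eps\to0}\|h^\eps\|_2^2\le\mathcal C_\kappa(U)+\tau .
\]
\end{prp}
\begin{proof}
Fix a cell solution $(U,h,\mu)$ with $E:=\|h\|_2^2+\int\sigma^{-1}d\mu^+<\mathcal C_\kappa(U)+\tau$. We write $\varlimsup$ for $\limsup_{\theta\to0}\limsup_{\eps\to0}$.

\emph{Step 1: mollification.} Put $j=2a(U)h$. For $t<0$ set $U=U_0$ and $j=0$. Then
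\[
\partial_tU+\partial_x\big(1_{t>0}f(U)\big)=D_y\cdot(D_yU-j)\qquad\text{for }t<T .
\]
Given $\theta$, take $K_i$ and $\phi_i$ from Proposition \ref{molli}. Let $K_i^\eps$ be the image of the density $K_i$ under the dilation by $\eps$. Define
\[
\tilde u=\sum_i\phi_i\,K_i^\eps*U,\qquad r=\sum_i\phi_i\,K_i^\eps*\big(1_{t>0}f(U)\big)-f(\tilde u)+\eps\partial_x\tilde u .
\]
As $\eps\to0$, we have $\tilde u\to U$ and $\tilde u(0)\to U_0$ in $L^1$. Convolve the equation with $K_i^\eps$, multiply by $\phi_i$ and sum. Since the derivatives of the $\phi_i$ sum to zero, we obtain
\begin{equation}\label{tilde}
\partial_t\tilde u+\partial_xf(\tilde u)=D\cdot D\tilde u-\partial_xr-D_y\cdot j+D_y\cdot F_\eps+g_\eps,\qquad F_\eps,g_\eps\to0\ \text{ in }L^2 .
\end{equation}
The function $r$ is bounded uniformly in $\eps$. For $t>\sqrt\eps$ it differs by $O(\eps)$ from $r_0(z)=r_{K(z)}[U_{z,\eps}](0)$. Put
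\[
r_1=\sgn(r_0)(|r_0|-\theta)_+1_{\{\sqrt\eps<t<T-\sqrt\eps\}},\qquad h_1=\frac{r_1}{2\sqrt\eps\,a(\tilde u)} .
\]
By \eqref{vac}, there is $c_\theta>0$ such that $\tilde u\in[c_\theta,1-c_\theta]$ wherever $r_1\ne0$. Thus $\sqrt\eps\,|h_1|\le C_\theta$. Also $h_1^2=p^\eps/\eps$, so
\begin{equation}\label{h1}
\varlimsup\|h_1\|_2^2\le\int\frac{d\mu^+}\sigma,\qquad\limsup_{\eps\to0}\int_0^T\|(r-r_1)(t)\|_\infty dt\le\theta T .
\end{equation}

\emph{Step 2: discarding the small flux.} Choose a Lipschitz function $\tilde a$ on $\R$ with $0\le\tilde a\le a$ and $\tilde a=a$ on $[c_\theta,1-c_\theta]$. Let $j'=j1_{\{|j|\le M\}}$, with $M$ to be chosen. Let $w$ be the real-valued solution of the equation with Lipschitz nonlinearities
\[
\partial_tw+\partial_xf(w)=D\cdot(Dw-\cJ),\qquad\cJ=(2\tilde a(w)h_1,\,j'),\qquad w(0)=U_0 .
\]
By \eqref{tilde}, the difference $e=w-\tilde u$ solves
\[
\partial_te+\partial_x(be)=D\cdot De+\partial_x(r-r_1)+D_y\cdot(j-j'-F_\eps)-g_\eps ,
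\]
where $be=f(w)-f(\tilde u)+2\sqrt\eps\,h_1(\tilde a(w)-\tilde a(\tilde u))$. We have $\|b\|_\infty\le C'_\theta$, independently of $\eps$ and $M$. Choose $M=M(\theta)$ with $(1+C_\theta')^{1/2}\|j-j'\|_2\le\theta$. By Lemma \ref{dual} and \eqref{h1},
\[
\Big|\int_Q(w-U)\psi\Big|\le C_\psi(\theta+o(1)),
\]
where $o(1)\to0$ as $\eps\to0$ for fixed $\theta$, independently of $\psi$.

Now let $\theta\to0$, with $\eps$ sufficiently small depending on $\theta$. Along any such sequence $\|\cJ\|_2$ is bounded and $w\to U$ in distributions. By \eqref{chain}, \eqref{energy} and Lemma \ref{comp}, the convergence is strong. Hence
\begin{equation}\label{strong}
\varlimsup\|w-U\|_1=0 .
\end{equation}

\emph{Step 3: truncation.} The function $w$ may approach or cross the values $0$ and $1$, where $a$ vanishes. Fix $\iota\in(0,1/4)$, and let $\eps<\iota^2<k<\iota$. Let $\Theta_k$ be the identity on $[k+\eps,1-k-\eps]$, with $\Theta_k'$ continuous, zero outside $[k,1-k]$, and affine on the two remaining intervals. Then $|\Theta_k(v)-v|$ is at most $\eps$ on $[k,1-k]$ and at most $2\iota$ on $[0,1]$. By \eqref{chain}, $w'=\Theta_k(w)$ solves \eqref{sk} with the control and additional source
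\[
h^\eps=\frac{\Theta_k'(w)\cJ}{2a(w')},\qquad g=-\Theta_k''(w)(Dw-\cJ)\cdot Dw+\big(f'(w')-f'(w)\big)\Theta_k'(w)\partial_xw .
\]
For fixed $\iota$ and $\theta$, $\sqrt\eps\,h^\eps$ is uniformly bounded. Where $\Theta_k'(w)\ne0$, we have $w\in[\iota^2,1-\iota^2]$, and $a(w)/a(w')\to1$ uniformly as $\eps\to0$. Hence
\[
|h^\eps|^2\le(1+o(1))\Big(h_1^2+1_{\{\iota^2\le w\le1-\iota^2\}}\frac{\sigma(U)}{\sigma(w)}|h|^2\Big).
\]
By \eqref{h1}, \eqref{strong} and dominated convergence, $\varlimsup\|h^\eps\|_2^2\le E$ for any choice of $k$.

We choose $k$ so that $g$ is small. The last term of $g$ is $O(\sqrt\eps)$ in $L^1$, by \eqref{energy}. Apply \eqref{chain} to the entropy $\eta\ge0$ with $\eta''=|\Theta_k''|$ which vanishes near $1/2$. Since $\eta(U_0)\le2\iota$, we get $\int\eta''(w)|Dw|^2\le4\iota+\int\eta''(w)|\cJ|^2$. Thus
\[
\|g\|_1\le C\iota+C\int_Q|\Theta_k''(w)|\,|\cJ|^2+o(1).
\]
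Let $\omega(v)=1/\max\{\iota^2,\min(v,1-v)\}$. This function is bounded and continuous, $\sigma\omega\le C$ uniformly in $\iota$, and
\[
\int_{\iota^2}^\iota|\Theta_k''(v)|\frac{dk}k\le2\omega(v).
\]
We have $|\cJ|^2\le4\sigma(w)h_1^2+4\sigma(U)|h|^2$, so \eqref{h1} and \eqref{strong} give $\varlimsup\int\omega(w)|\cJ|^2\le CE$. Averaging over $k$, we can therefore choose $k=k(\theta,\eps)$ such that
\[
\varlimsup\|g\|_1\le C\iota+CE/\log(1/\iota).
\]
By Lemma \ref{kato}(i) with $\zeta=1$ and by \eqref{strong}, a bound of the same form holds for $\varlimsup\|S_{\eps,\kappa}(h^\eps)-U\|_1$. Taking first $\iota$ and then $\theta$ small proves the proposition.
\end{proof}

\subsection{From the cells to the torus}
\begin{proof}[Proof of Theorem \ref{gamma}]
\emph{Step 1: the cell problem.} For cell data $U_0,G$ and $A\le\infty$, put
\[
\Lambda^A_{\eps,\kappa}(U_0,G)=\sup_{\sqrt\eps\|h\|_\infty\le A}\Big\{\int_QG(t,x,S_{\eps,\kappa}(h))\,dz-\|h\|_2^2\Big\}.
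\]
This number is at most $T\|G\|_\infty$ in absolute value, and only controls with $\|h\|_2^2\le2T\|G\|_\infty$ matter. It is Lipschitz in $G$ for the uniform norm and, by Lemma \ref{kato}, in $U_0\in L^1(\T)$. The constants do not depend on $\eps,\kappa,A$. Lemma \ref{liminf}(i) and Proposition \ref{recov} give
\begin{equation}\label{cellconv}
\lim_{A\to\infty}\liminf_{\eps\to0}\Lambda^A_{\eps,\kappa}=\limsup_{\eps\to0}\Lambda^\infty_{\eps,\kappa}=\Lambda_\kappa .
\end{equation}

\emph{Step 2: linear functionals.} For $G\in\mathrm{Lip}(Q\times[0,1])$ let $L_\eps^A(G)=\sup_\nu\{\int G\,d\nu-I_\eps^A(\nu)\}$. Fix a small $\kappa$. Cover $\T^{N-1}$, up to a set of measure $o(1)$, by disjoint cubes $Y$ of side $\sqrt{\eps/\kappa}$. Rescaling $Y$ to the unit cube turns the equation for $S_\eps$ into \eqref{sk} with parameter $\kappa$.

Given a control $h$, let $h^Y$ be its rescaled restriction to $Y$. Let $u_0^Y(x)$ be the average of $u_0(x,\cdot)$ over $Y$, and let $w^Y=S_{\eps,\kappa}(h^Y)$ be the periodic solution with this datum. Inside the cube, $w^Y$ and the rescaled $S_\eps(h)$ solve the same equation. Apply Lemma \ref{kato}(i) with a cutoff supported in the cube and equal to one at distance at least $\kappa^{1/4}$ from its boundary. In the rescaled variables, the $L^1$ distance of the two solutions is at most
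\[
\frac T{|Y|}\int_Y\|u_0^y-u_0^Y\|_{L^1(\T)}\,dy+C\kappa^{1/4}(1+\|h^Y\|_2).
\]
The first term tends to zero after averaging over the cubes. The controls $h^Y$ can be chosen independently of each other, and $\|h\|_2^2\ge\sum_Y|Y|\|h^Y\|_2^2$, with equality if $h$ vanishes off the cubes. Using the Lipschitz properties of Step 1, we obtain
\[
\Big|L^A_\eps(G)-\int\Lambda_{\eps,\kappa}^A(u_0^y,G^y)\,dy\Big|\le C_G\kappa^{1/4}+o(1).
\]
By \eqref{cellconv} and Fatou's lemma, both $\lim_A\liminf_\eps L_\eps^A(G)$ and $\limsup_\eps L_\eps^\infty(G)$ lie within $C_G\kappa^{1/4}$ of $\int\Lambda_\kappa(u_0^y,G^y)dy$.

Applied to data independent of $y$, this shows that $\Lambda_\kappa$ converges as $\kappa\to0$. Replacing $U(t,x,y)$ by $U(t,x,ky)$ gives $\Lambda_{\kappa/k^2}\ge\Lambda_\kappa$ for $k\in\mathbb N$, so the limit is $\Lambda$. We conclude that
\begin{equation}\label{linear}
\lim_{A\to\infty}\liminf_{\eps\to0}L^A_\eps(G)=\lim_{\eps\to0}L_\eps^\infty(G)=\int\Lambda(u_0^y,G^y)\,dy .
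\end{equation}

\emph{Step 3: convexity.} Every sequence $\eps\to0$ has a subsequence along which $I^A_\eps$ $\Gamma$-converges to some $I^A$, for every $A\in\mathbb N\cup\{\infty\}$. Since $\Y$ is compact, $\inf(I_\eps^A+\Phi)\to\min(I^A+\Phi)$ for continuous $\Phi$; see \cite{DM} for both facts. We claim that $I^A$ is convex.

Let $h^{1,\eps}$ and $h^{2,\eps}$ be the controls of recovery sequences for two points $\nu^1,\nu^2$ where $I^A$ is finite. Let $O_k$ be the set where the fractional part of $ky_1$ is less than $1/2$. Use $h^{1,\eps}$ on $O_k$ and $h^{2,\eps}$ on its complement. Apply Lemma \ref{kato}(i) with $\kappa=\eps$ and fixed cutoffs inside the stripes. The errors are $O(\sqrt\eps)$, so the solutions converge in $\Y$ to $\nu_k=1_{O_k}\nu^1+1_{O_k^c}\nu^2$. Exchanging the two controls produces $\nu_k'=1_{O_k}\nu^2+1_{O_k^c}\nu^1$. Adding the costs, we get
\[
I^A(\nu_k)+I^A(\nu_k')\le I^A(\nu^1)+I^A(\nu^2).
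\]
As $k\to\infty$, both $\nu_k$ and $\nu'_k$ tend to $(\nu^1+\nu^2)/2$. Since $I^A$ is lower semicontinuous, it is convex.

Thus $I^\infty$, and the lower semicontinuous envelope of the decreasing limit $\inf_{A<\infty}I^A$, are closed convex functions. By \eqref{linear}, both have the Legendre transform $G\mapsto\int\Lambda(u_0^y,G^y)dy$. By the Fenchel--Moreau theorem both are equal to $I$. This proves the $\Gamma$-convergence and \eqref{bounded}.
\end{proof}

\section{Large deviations}
\subsection{The Laplace principle}
\begin{proof}[Proof of Theorem \ref{main}]
Let $\Phi\in C(\Y)$. It suffices to prove \eqref{laplace} along subsequences for which \eqref{bounded} holds. Note that $u\mapsto\Phi(\nu_u)$ is bounded and uniformly continuous for the $L^1$ distance. The variational representation of Budhiraja and Dupuis \cite{BD} gives
\begin{equation}\label{rep}
-\gamma\log\E\,e^{-\Phi(\nu_{u^\eps})/\gamma}=\inf_h\E\big[\|h\|_2^2+\Phi(\nu_{u^{\eps,h}})\big].
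\end{equation}
The infimum is over predictable $h$ with $\|h\|_2$ essentially bounded, and $u^{\eps,h}$ solves \eqref{spde} with $W$ replaced by $W+\sqrt{2/\gamma}\int_0^\cdot h$. This adds the drift $-2D\cdot(a(u)h_\delta)$, where $D=\sqrt\eps\,\nabla$ and the subscript $\delta$ denotes convolution with $\rho_\delta$.

Let $\E\|h\|_2^2\le M$. By It\^o's formula and \eqref{ito}, $\E\|Du^{\eps,h}\|_2^2\le C_M$. Repeat the proof of Lemma \ref{kato}(ii) for $u^{\eps,h}-S_\eps(h_\delta)$ and take expectations. The It\^o correction takes the place of $\|F\|_2^2$. By \eqref{ito} and $\delta^2\le\eps$, its mean is at most
\[
C_M(\gamma\delta^{-N}+\eps\gamma\delta^{-N-2})\le2C_M\eps\gamma\delta^{-N-2}.
\]
Optimizing in $\lambda$, we get
\begin{equation}\label{close}
\E\|u^{\eps,h}-S_\eps(h_\delta)\|_1\le C_M(\gamma\delta^{-N-2})^{1/2}\to0 .
\end{equation}
In \eqref{rep} we may restrict to $\E\|h\|_2^2\le2\|\Phi\|_\infty$. Since $\|h_\delta\|_2\le\|h\|_2$, \eqref{close} shows that \eqref{rep} is at least $\inf(I_\eps^\infty+\Phi)-o(1)$. By Theorem \ref{gamma} this tends to $\min(I+\Phi)$.

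For the opposite inequality, fix $A<\infty$. Let $h$ be deterministic controls, with $\sqrt\eps\,\|h\|_\infty\le A$, which attain $\inf(I_\eps^A+\Phi)$ up to $o(1)$. They are bounded in $L^2$. With $w=S_\eps(h)$, the function $w_\delta$ solves \eqref{sk} with control $h_\delta$ and the additional term $D\cdot F$, where
\[
F=2a(w_\delta)h_\delta-2(a(w)h)_\delta+\eps^{-1/2}\big(f(w_\delta)-f(w)_\delta,\,0\big).
\]
As $a$ and $f$ are Lipschitz, \eqref{energy} gives $\|F\|_2\le C_A\eps^{-1/2}\delta\|\nabla w\|_2\le C_A\delta/\eps$. By Lemma \ref{kato}(ii) with $\lambda=\delta/\sqrt\eps$,
\[
\|S_\eps(h_\delta)-w\|_1\le C_A\delta\eps^{-3/2}+T\|(u_0)_\delta-u_0\|_1+\|w_\delta-w\|_1\to0 .
\]
Together with \eqref{close}, this shows that \eqref{rep} is at most $\inf(I^A_\eps+\Phi)+o(1)$. Let $\eps\to0$ and then $A\to\infty$, and use \eqref{bounded}.
\end{proof}

\subsection{Properties of the rate function}
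\begin{proof}[Proof of Theorem \ref{props}]
(i) Theorem \ref{gamma} and Lemma \ref{liminf}(ii) give $I(\nu_u)\ge H(u)$. Conversely, let $H(u)<\infty$. Write $\mu=\mu_y\,dy+\mu'$, where $\mu'$ is carried by a Lebesgue null set of values of $y$. Test Definition \ref{JV} with products of a function of $(t,x)$ and a function of $y$. It follows that, for a.e.\ $y$, the section $u^y$ has datum $u_0^y$ and entropy production $\mu_y$. So $u^y$ is a cell solution which is constant in the transversal variable and has control zero. By \eqref{Lam} and \eqref{rate},
\[
I(\nu_u)\le\int\Big(\int\frac{d\mu_y^+}\sigma\Big)dy\le H(u).
\]
The function $\nu\mapsto\int|v-u(z)|\,d\nu$ is continuous on $\Y$ and vanishes only at $\nu_u$. So the statement on probabilities follows from Theorem \ref{main}.

(ii) Let $f''(\bar u)>0$, and choose $\alpha<\bar u<\beta$ close to $\bar u$. In the concave case exchange $\alpha$ and $\beta$. The jumps $(\bar u,\alpha)$, $(\alpha,\beta)$, $(\beta,\bar u)$ have increasing speeds. Let them issue from one point at $t=0$, and after a short time continue by the Kruzhkov solution. This gives $u$ with $H(u)<\infty$. By (i) and convexity, $I$ is finite at $(\nu_u+\nu_{\bar u})/2$. The barycentre jumps from $\bar u$ to $(\bar u+\alpha)/2$ along a line of speed $s_{(\bar u,\alpha)}$. This violates the Rankine--Hugoniot condition.

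(iii) Put $\lambda=\min(\bar u,1-\bar u)/2$, $\kappa=1/T$, and
\[
U=\bar u+\lambda\frac tT\cos(2\pi y_1),\qquad B=\Big(\frac{\lambda\sin(2\pi y_1)}{2\pi\sqrt T},0,\dots,0\Big).
\]
Then $\partial_tU=D_y\cdot B$. So $U$ is a cell solution with $\mu=0$ and $h=(D_yU-B)/(2a(U))=O(T^{-1/2})$. Let $\nu$ be the Young measure whose value at $(t,x,y)$ is the law of $U(t,\cdot)$. By \eqref{rate}, $I(\nu)\le\mathcal C_\kappa(U)\le C$. Also $\int|v-\bar u|\,d\nu=c_1T$, with $c_1>0$ independent of $T$. It now suffices to prove that for every $\iota>0$ there is $C_\iota$, independent of $T$, such that
\begin{equation}\label{inter}
\int_Q|u-\bar u|\le\iota T+C_\iota(1+H(u)).
\end{equation}
Indeed, \eqref{inter} bounds $H$ from below by a continuous affine function of $\nu_u$. The same bound then holds for $H^{**}$, and we take $\iota=c_1/2$.

By the proof of (i), it is enough to treat a section $u(t,x)$ with entropy production $\mu$. We use an interaction estimate in the spirit of \cite{T,GP}. The quadratic entropy shows that the total variation of $\mu$ is at most $C(1+H(u))$. Let $\psi$ be the primitive of $u-\bar u$ in $x$ with mean zero. Then $|\psi|\le1$ and $\partial_t\psi=\int_\T f(u)dx-f(u)$. Test the equation for the entropy $\eta=f$ with the Lipschitz function $\psi$, cut off near $t=T$. This gives
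\[
\int_0^T\!\!\iint\Xi\big(u(t,x),u(t,x')\big)\,dx\,dx'\,dt\le C(1+H(u)),
\]
where $\Xi(v,v')=(v-v')(q(v)-q(v'))-(f(v)-f(v'))^2$ and $q'=(f')^2$. As in Lemma \ref{comp}, $\Xi>0$ off the diagonal. By compactness, every probability measure $P$ on $[0,1]$ with mean $\bar u$ satisfies $\int|v-\bar u|\,dP\le\iota+C_\iota\iint\Xi\,dP\,dP$. Applying this to the law of $u(t,\cdot)$ proves \eqref{inter}.

(iv) Suppose that $I(dz\otimes\pi)<\infty$. By Theorem \ref{gamma} there are controls $h^\eps$, bounded in $L^2$, such that $w^\eps=S_\eps(h^\eps)$ converges to $dz\otimes\pi$ in $\Y$. Let $E^\eps$ be the time marginal of $(|Dw^\eps|^2+|h^\eps|^2)dz$. Along a subsequence $E^\eps$ converges weakly to a finite measure $E$, and $E((0,1/k])\to0$ as $k\to\infty$. With $\tau_k=k^{-2}$, we can therefore choose $\eps_k=o(\tau_k)$ such that
\[
E^{\eps_k}([\tau_k/k,k\tau_k])\to0,\qquad\frac1{\tau_k}\int_{\tau_k}^{2\tau_k}\|w^{\eps_k}(t)-\bar u\|_1\,dt\to c_*:=\int|v-\bar u|\,d\pi>0 .
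\]
Put
\[
V_k(t,x,y)=w^{\eps_k}\big(\tau_kt,\ x_k+\tau_kx,\ y_k+\sqrt{\eps_k\tau_k}\,y\big).
\]
This function solves \eqref{sk} with parameters $(\eps_k/\tau_k,1)$ and a rescaled control $h_k$. Suppose $(x_k,y_k)$ is uniformly distributed on $\T^N$. Then the mean of $\int(|DV_k|^2+|h_k|^2)e^{-|x|-|y|}$ over a time interval $(s,s')$ is a constant times $E^{\eps_k}((\tau_ks,\tau_ks'))$. By Markov's inequality we can choose $(x_k,y_k)$ so that this integral is bounded on $(0,k)$ and tends to zero on $(1/k,k)$, while
\begin{equation}\label{nontriv}
\int_{(1,2)\times(0,1)^N}|V_k-\bar u|\ge c_*/2 .
\end{equation}
By Lemma \ref{comp}, a subsequence converges in $L^1_{loc}$ to a function $V(t,x)$. It is a weak solution of the conservation law with datum $\bar u$, and it has no entropy production in $\{t>0\}$. Hence, for a.e.\ $v$, $1_{V>v}$ is a function of $x-f'(v)t$. So $V(t)$ converges in $L^1_{loc}$ as $t\to0$, necessarily to $\bar u$. It follows that $1_{V>v}=1_{\bar u>v}$ for a.e.\ $v$, that is, $V=\bar u$. This contradicts \eqref{nontriv}.
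\end{proof}

\end{document}
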